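\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,mathrsfs}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\scrC}{\mathscr{C}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\numberwithin{equation}{section}
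\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}

\begin{document}

\title[Gibbs dynamics for the cubic Szeg\H o equation]{Inverse spectral theory and Gibbs dynamics for the cubic Szeg\H o equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the flow of the renormalised cubic Szeg\H o equation for almost every initial condition with respect to the Gibbs measure, and prove that it is unique and preserves this measure. We linearise the flow by solving an inverse spectral problem with independent random gaps and phases.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Overview}
Write $P$ for the Szeg\H o projection of $L^2(\bbT)$ onto the Hardy class $\calH^2$. The \emph{cubic Szeg\H o equation}
\begin{equation}
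i\partial_t u=P(\abs{u}^2u),\qquad u=\sum_{n\geq0}x_nz^n,
\label{a1}
\end{equation}
of G\'erard and Grellier \cite{GG10} is a completely integrable Hamiltonian system without dispersion. It conserves the quantity $\sum(n+1)\abs{x_n}^2$. One therefore expects it to preserve the law $\mu$ of the random series
$$
\sum_{n\geq0}\frac{g_n}{\sqrt{n+1}}\,z^n,
$$
where the $g_n$ are independent standard complex Gaussian variables. The same is expected of the Gibbs measure, which has a density with respect to $\mu$.

The difficulty is to define the flow. It exists on $\calH^2$ and has no continuous extension to Sobolev spaces of negative order \cite{GP23}, whereas $\mu(\calH^2)=0$. After the usual renormalisation, the nonlinearity makes sense almost everywhere. However, its $n$-th coefficient exceeds $x_n$ by a factor of order $\log n$, so it is not a smoother perturbation; in the language of \cite{DNY}, the problem is probabilistically critical. The compactness method of \cite{BTT} produces stationary solutions, but does not show that they are determined by their initial values. To our knowledge, the existence of a flow has remained open.

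Here we settle this question, using the algebra of complex Cauchy matrices developed by G\'erard and Pushnitski in \cite{GP19}. We show that:
\begin{itemize}
\item
The whole sequence of Galerkin approximations converges to a global flow, which preserves $\mu$ and the Gibbs measure.
\item
This flow accounts for all random solutions whose laws have densities bounded in $L^p(\mu)$, $p>1$.
\item
The inverse spectral map extends to $\mu$-almost all symbols and turns the flow into a rotation on an infinite dimensional torus.
\end{itemize}

\subsection{The renormalised equation}
We regard the $x_n$ as coordinate functions on the space of formal power series, and set $\omega_n=n+1$ and $h_n=\sum_{j=1}^n1/j$. The Sobolev space $W^{\gamma,2}$ has the norm $(\sum\omega_n^{2\gamma}\abs{x_n}^2)^{1/2}$. The symbols $\norm{\cdot}$, $(\cdot,\cdot)$ refer to $\calH^2$, and $\norm{\cdot}_p$ refers to $L^p(\mu)$. Let $P_Nu=\sum_{n<N}x_nz^n$; for a function $F$ of $u$, we write $F^{[N]}=F\circ P_N$.

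Multiplication by $e^{2it\norm{u}^2}$ transforms smooth solutions of \eqref{a1} into solutions of $i\partial_tu=P(\abs u^2u)-2\norm u^2u$. In coordinates, this equation reads
\begin{equation}
i\dot x_n=b_n,\qquad
b_n=\sideset{}{'}\sum_{k+l=m+n}x_kx_l\ov x_m-\abs{x_n}^2x_n,
\label{a2}
\end{equation}
where the prime indicates that $m\neq k$ and $m\neq l$. The functions $b_n^{[N]}$ converge in $L^2(\mu)$ and almost everywhere (Lemma~\ref{lma.c1}). We denote the limit again by $b_n$; this gives a meaning to \eqref{a2} for rough $u$.

The \emph{Galerkin flow} $\Phi_N(t)$ is defined by $i\dot x_n=b_n^{[N]}$ for $n<N$ and $\dot x_n=0$ for $n\geq N$. It is Hamiltonian and conserves $\sum_{n<N}\omega_n\abs{x_n}^2$, so it is global and preserves $\mu$. It also conserves the Wick ordered mass and energy
$$
\calN_N=\norm{P_Nu}^2-h_N,\qquad
\calE_N=\norm{P_Nu}_{L^4(\bbT)}^4-4h_N\norm{P_Nu}^2+2h_N^2 .
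$$
These converge in $L^2(\mu)$ to functions $\calN$, $\calE$. Up to normalisation, the \emph{Gibbs measure} is $e^{-\calE/2}\dd\mu$.

\subsection{Main result: existence and uniqueness of the flow}
Let $v(t)$, $t\in\bbR$, be a random power series with coefficients continuous in $t$, defined on any probability space. We call $v$ an \emph{admissible solution} if two conditions hold. First, for some $p>1$ the law of $v(t)$ has a density with respect to $\mu$ whose $L^p(\mu)$ norm is locally bounded in $t$. Second, almost surely
\begin{equation}
x_n(v(t))=x_n(v(0))-i\int_0^tb_n(v(t'))\,\dd t',\qquad n\geq0,\quad t\in\bbR.
\label{a3}
\end{equation}

\begin{theorem}\label{thm.flow}
\begin{enumerate}[\rm (i)]
\item
For all $T,\gamma>0$, the maps $u\mapsto\Phi_N(\cdot)u$ converge as $N\to\infty$ in $L^2(\mu;C([-T,T];W^{-\gamma,2}))$. For $\mu$-almost every $u$, the limit $v(t)=\Phi(t)u$ satisfies \eqref{a3} and $v(0)=u$.
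\item
Each $\Phi(t)$ preserves $\mu$. For all $t,t'\in\bbR$ we have, almost everywhere,
$$
\Phi(t+t')=\Phi(t)\circ\Phi(t'),\qquad \calN\circ\Phi(t)=\calN,\qquad \calE\circ\Phi(t)=\calE .
$$
In particular, the Gibbs measure is invariant.
\item
If $v$ is an admissible solution, then almost surely $v(t)=\Phi(t)v(0)$ for all $t$.
\end{enumerate}
\end{theorem}

\subsection{Hankel operators with rational symbols}
Let $S$ be the operator of multiplication by $z$ in $\calH^2$. To a bounded symbol $u$ one associates the anti-linear Hankel operators $H_uf=P(u\ov f)$ and $K_u=S^*H_u$. They satisfy
\begin{equation}
K_u^2=H_u^2-(\cdot,u)u,\qquad \Tr H_u^2=\sum_{n\geq0}\omega_n\abs{x_n}^2.
\label{a4}
\end{equation}
For $d\geq1$, consider the spectral data
\begin{equation}
s_1>\wt s_1>\dots>s_d>\wt s_d>0,\qquad \psi,\wt\psi\in\bbT^d,
\label{a5}
\end{equation}
and the complex Cauchy matrix
$$
\scrC(z)=\biggl\{\frac{s_j-z\wt s_k\psi_j\wt\psi_k}{s_j^2-\wt s_k^2}\biggr\}_{j,k=1}^d .
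$$
We use the following known facts. Part (i) is in \cite{GG17}, with a direct algebraic proof in \cite{GP19}; parts (ii) and (iii) are in \cite{GG12,GG17}.

\begin{proposition}\label{prp.a}
\begin{enumerate}[\rm (i)]
\item
The matrix $\scrC(z)$ is invertible for $\abs z\leq1$. For
\begin{equation}
u(z)=(1,\dots,1)\,\scrC(z)^{-1}\psi,
\label{a6}
\end{equation}
the non-zero eigenvalues of $H_u^2$ and $K_u^2$ are simple and equal to $s_j^2$ and $\wt s_k^2$ respectively.
\item
Formula \eqref{a6} defines a diffeomorphism from the set \eqref{a5} onto an open subset $\calM_d$ of the complex manifold of irreducible fractions $A/B$, where $\deg A<d=\deg B$, $B(0)=1$ and $B(z)\neq0$ for $\abs z\leq1$. On $\calM_d$, the symplectic form $\Im(\cdot,\cdot)$ is a non-zero constant multiple of
$$
\sum_{j=1}^d\bigl(\dd(s_j^2)\wedge\dd\arg\psi_j+\dd(\wt s_j^2)\wedge\dd\arg\wt\psi_j\bigr).
$$
\item
The flow of \eqref{a1} fixes $s_j$, $\wt s_k$ and multiplies $\psi_j$, $\wt\psi_k$ by $e^{-its_j^2}$, $e^{it\wt s_k^2}$ respectively.
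\end{enumerate}
\end{proposition}

\subsection{Main result: inverse spectral problem}
Let $(\Omega,\bbP)$ be the product space of independent random variables $\alpha_j,\beta_j,\psi_j,\wt\psi_j$, $j\geq1$. The \emph{gaps} $\alpha_j,\beta_j$ are exponential with mean $1/j$, and the \emph{phases} $\psi_j,\wt\psi_j$ are uniform on $\bbT$. Put
$$
y_j=\sum_{i<j}(\alpha_i+\beta_i),\qquad \wt y_j=y_j+\alpha_j,\qquad Z_d=\sum_{j\leq d}(\beta_j-\alpha_j).
$$
Almost surely, $y_j\to\infty$ and $Z_d$ has a finite limit $Z$. Let $u_d$ be the random rational function \eqref{a6} built from the first $d$ pairs of phases and from
\begin{equation}
s_j^2=y_{d+1}-y_j,\qquad \wt s_j^2=y_{d+1}-\wt y_j,\qquad j\leq d.
\label{a7}
\end{equation}
Thus every singular value tends to infinity with $d$, while the differences of their squares stay fixed. Finally, set $\lambda_j=Z-y_j$ and $\wt\lambda_k=Z-\wt y_k$. Let $\Theta_t$ be the measure preserving flow on $\Omega$ which fixes the gaps and acts on the phases by
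$$
\psi_j\mapsto e^{-it\lambda_j}\psi_j,\qquad \wt\psi_k\mapsto e^{it\wt\lambda_k}\wt\psi_k .
$$

\begin{theorem}\label{thm.inv}
\begin{enumerate}[\rm (i)]
\item
The sequence $u_d$ converges in $L^2(\Omega;W^{-\gamma,2})$ for every $\gamma>0$. The law of the limit $u_\infty$ is $\mu$.
\item
The map $u_\infty$ is injective on a set of full measure, and so is an isomorphism of probability spaces. For every $t$, almost surely $\Phi(t)u_\infty=u_\infty\circ\Theta_t$.
\end{enumerate}
\end{theorem}

\subsection{Related results and alternative methods}
In \cite{Bo}, the Gibbs dynamics of the cubic Schr\"odinger equation on $\bbT^2$ was constructed by splitting the solution into a linear part and a smoother remainder; the renormalisation \eqref{a2} comes from there. This method was greatly extended in \cite{DNY}. For the equation $i\partial_tu=\abs D^au+\abs u^2u$ on the circle, the Gibbs dynamics was obtained in \cite{ST} for a range of exponents, and in \cite{LW} for all $a>1$. At the endpoint $a=1$ one has the half-wave equation, whose resonant model is \eqref{a1}.

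In \cite{Oh}, it was shown that randomising the data in \eqref{a1} gives no nonlinear smoothing. The paper \cite{CT} studies the transport by \eqref{a1} of Gaussian measures carried by $\calH^2$, where a deterministic flow is available.

In \cite{BTT}, which is the closest work to ours, the compactness method of \cite{AC} was applied to several equations, including the half-wave equation. For \eqref{a2}, this method shows that a subsequence of the Galerkin approximations converges in law to a stationary solution. It gives neither uniqueness nor the group property; Theorem~\ref{thm.flow} supplies both. We make no claim about the half-wave equation itself.

Several ideas below have precedents. A Gibbs measure was expressed in action-angle variables in \cite{MV}, and integrability was used to construct a flow for rough random data in \cite{KMV}. Lemma~\ref{lma.c2} is a form of the classical KMS condition, see \cite{AS}. Uniqueness is related to the essential self-adjointness of a Liouville operator in \cite{AF}, and generators are estimated through the Wiener chaos decomposition in \cite{GuP}.

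\subsection{Some ideas of the proof}
Let $\calP$ be the space of polynomials in finitely many of the variables $x_n,\ov x_n$, and write $\partial_n=\partial/\partial x_n$, $\ov\partial_n=\partial/\partial\ov x_n$. Along solutions of \eqref{a2} we have $i\dot F=\calL F$, where
$$
\calL F=\sum_n\bigl(b_n\partial_nF-\ov b_n\ov\partial_nF\bigr),\qquad F\in\calP.
$$
Define the self-adjoint operators $\calL_N$ in $L^2(\mu)$ by $e^{-it\calL_N}F=F\circ\Phi_N(t)$. Their domains contain $\calP$, and $\calL_NF\to\calL F$ for $F\in\calP$. Hence the \emph{Liouville operator} $\calL$ is symmetric; we use the same letter for its closure. Theorem~\ref{thm.flow} rests on the following statement.

\begin{theorem}\label{thm.L}
Each $x_n$ lies in the domain of every power of $\calL$, and
\begin{equation}
\norm{\calL^kx_n}_2\leq C_n^{k+1}k!,\qquad k\geq0.
\label{a8}
\end{equation}
The operator $\calL$ is self-adjoint.
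\end{theorem}

Gaussian estimates show that $\calL^kx_n$ exists, but we do not know how to derive \eqref{a8} from them. Instead, we construct one stationary solution, $u_\infty\circ\Theta_t$, and read \eqref{a8} off its time derivatives. The point is that a suitably normalised Cauchy matrix is orthogonal. Averaging over the phases therefore replaces \eqref{a6} by a product of doubly substochastic matrices, which can be bounded independently of $d$.

\subsection{The structure of the paper}
Section~\ref{sec.b} contains the estimates for Cauchy matrices and the construction of $u_\infty$. Section~\ref{sec.c} identifies the law of $u_\infty$ and the limit of the nonlinearity. Section~\ref{sec.d} proves Theorem~\ref{thm.L} and then completes the proofs of the two main results.

\section{Random Cauchy matrices}\label{sec.b}

\subsection{Preliminaries}
Fix $d$, take the data \eqref{a7}, and put $M=y_{d+1}=s_1^2$. Indices run from $1$ to $d$, and $D(a)$ is the diagonal matrix with entries $a_j$. Define $\tau_j,\varkappa_k>0$ and the matrix $V$ by
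\begin{equation}
\tau_j^2=\alpha_j\prod_{i\neq j}\frac{\wt y_i-y_j}{y_i-y_j},\qquad
\varkappa_k^2=\alpha_k\prod_{i\neq k}\frac{y_i-\wt y_k}{\wt y_i-\wt y_k},\qquad
V_{jk}=\frac{\tau_j\varkappa_k}{\wt y_k-y_j}.
\label{b1}
\end{equation}
Note that $\wt y_k-y_j=s_j^2-\wt s_k^2$. We take three facts from \cite[Section 2]{GP19}. First,
\begin{equation}
m(\zeta):=\prod_i\frac{\wt y_i-\zeta}{y_i-\zeta}=1+\sum_j\frac{\tau_j^2}{y_j-\zeta},\qquad
\frac1{m(\zeta)}=1-\sum_k\frac{\varkappa_k^2}{\wt y_k-\zeta}.
\label{b2}
\end{equation}
Second, $V$ is orthogonal. Third,
\begin{equation}
V\varkappa=\tau,\qquad VD(\wt s^2)V^\top=D(s^2)-\tau\tau^\top .
\label{b3}
\end{equation}
In particular, $\tau_j\leq s_j$, and $D(s)^{-1}VD(\wt s)$ is a contraction.

Let $\rho_q=\sum_nx_{n+q}\ov x_n$, $q\geq0$, and $\rho_{-q}=\ov\rho_q$ be the Fourier coefficients of $\abs u^2$.

\begin{lemma}\label{lma.b1}
Let $\Sigma=D(\psi/s)VD(\wt s\wt\psi)V^\top$ and $w=D(\psi/s)\tau$. Then
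$$
x_n(u_d)=\tau^\top\Sigma^nw,\qquad \rho_q(u_d)=\tau^\top\Sigma^q\tau,\qquad n,q\geq0.
$$
\end{lemma}
\begin{proof}
We have $D(\tau)\scrC(z)D(\varkappa)=D(s)(I-z\Sigma)V$. Since $V\varkappa=\tau$, formula \eqref{a6} becomes $u_d(z)=\tau^\top(I-z\Sigma)^{-1}w$, which gives the first claim. As $\scrC(z)$ is invertible for $\abs z\leq1$, we have $\Sigma^n\to0$. By \eqref{b3}, $ww^*=I-\Sigma\Sigma^*$. Hence $\sum_n\Sigma^nww^*\Sigma^{*n}=I$, and the second claim follows.
\end{proof}

A \emph{path of order $n$} is a sequence of indices $\pi=(j_0,k_1,j_1,\dots,k_n,j_n)$. Put
\begin{gather*}
c^{(d)}_\pi=\tau_{j_0}\prod_{a=1}^n\Bigl(\frac{\wt s_{k_a}}{s_{j_{a-1}}}V_{j_{a-1}k_a}V_{j_ak_a}\Bigr)\frac{\tau_{j_n}}{s_{j_n}},
\qquad
\Psi_\pi=\prod_{a=0}^n\psi_{j_a}\prod_{a=1}^n\wt\psi_{k_a},
\\
\xi^{(d)}_\pi=Z_d-\sum_{a=0}^ny_{j_a}+\sum_{a=1}^n\wt y_{k_a},
\qquad
Y_\pi=\sum_{a=0}^ny_{j_a}+\sum_{a=1}^n\wt y_{k_a}.
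\end{gather*}
If some index exceeds $d$, we set $c_\pi^{(d)}=0$. By \eqref{a4}, $\norm{u_d}^2=\sum_{j\leq d}\alpha_j$, so $Z_d=M-2\norm{u_d}^2$. By Proposition~\ref{prp.a}(iii), the flow of \eqref{a2} multiplies the term of $x_n$ indexed by $\pi$ by $\exp(-it\xi_\pi^{(d)})$. Thus, summing over paths of order $n$,
\begin{equation}
x_n(u_d)=\sum_\pi c^{(d)}_\pi\Psi_\pi,\qquad b_n(u_d)=\sum_\pi\xi^{(d)}_\pi c^{(d)}_\pi\Psi_\pi .
\label{b4}
\end{equation}
At most $n!(n+1)!$ paths give the same monomial $\Psi_\pi$. Therefore, if the $a_\pi$ depend only on the gaps and $\bbE_\psi$ denotes the average over the phases, then
\begin{equation}
\bbE_\psi\Bigl\lvert\sum_\pi a_\pi\Psi_\pi\Bigr\rvert^2\leq n!(n+1)!\sum_\pi\abs{a_\pi}^2 .
\label{b5}
\end{equation}

\subsection{Estimates uniform in the rank}
We call a non-negative random variable $\Lambda$, depending on $d$, \emph{tame} if $\sup_d\bbE\Lambda^p<\infty$ for some $p>0$. Sums, products and positive powers of tame variables are tame.

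For a vector $f$ indexed by the points $y_j$, let $\abs f_\theta^2=\sum_je^{2\theta y_j}\abs{f_j}^2$; for vectors indexed by the $\wt y_k$, we use the weights $e^{2\theta\wt y_k}$. Put $\delta=1/64$, $\ell=\sqrt{M+1}$ and
$$
p_j=\tau_j^2/\ell,\qquad p'_j=\ell\,\tau_j^2/s_j^2,\qquad \wt p_k=\ell\,\varkappa_k^2 .
$$

\begin{lemma}\label{lma.b2}
The norms $\abs p_\delta$, $\abs{p'}_\delta$, $\abs{\wt p}_\delta$ are tame.
\end{lemma}
\begin{proof}
1) Let $\sigma=1$ on the intervals $(y_j,\wt y_j)$ and $\sigma=-1$ on the intervals $(\wt y_j,y_{j+1})$. Put $\Delta(y)=\int_y^M\sigma$ and
$$
K_0=\max_{j\leq d}\,j^{1/4}\max_{[y_j,y_{j+1}]}\abs\Delta,\qquad
K_1=\max_{j\leq d}\,(y_{j+1}-2h_j)_+ .
$$
We claim that $e^{K_0}$ and $e^{K_1}$ are tame. An exponential variable $X$ of mean one satisfies
\begin{equation}
\bbE e^{t(X-1)}\leq e^{t^2},\qquad\abs t\leq1/2.
\label{b6}
\end{equation}
Since $y_{j+1}-2h_j$ is a martingale, \eqref{b6} and Doob's inequality give $\bbP(K_1>r)\leq Ce^{-r/2}$. Next, the maximum of $\abs\Delta$ on $[y_j,y_{j+1}]$ is attained at $y_j$, $\wt y_j$ or $y_{j+1}$, and
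$$
\Delta(y_j)=\sum_{i=j}^d(\alpha_i-\beta_i),\qquad \Delta(\wt y_j)=\Delta(y_{j+1})-\beta_j .
$$
By \eqref{b6}, at each of these three points $\bbE\exp(\pm\sqrt j\,\Delta/2)\leq C$. So for $r\geq1$,
$$
\bbP(K_0>r)\leq C\sum_j\exp(-rj^{1/4}/2)\leq Ce^{-r/4},
$$
and the claim follows.

2) Put $\eta(y)=\min\{1,e^{(K_1+2-y)/8}\}$. For $y\in[y_j,y_{j+1}]$ we have $y\leq2\log j+2+K_1$, that is, $j^{-1/4}\leq\eta(y)$. Thus $\abs\Delta\leq K_0\eta$ on $[0,M]$. Consider the points
\begin{equation}
\zeta=y+i\eps,\qquad 0\leq y\leq M,\quad \eta(y)\leq\eps\leq1.
\label{b7}
\end{equation}
Since $\eta=1$ on $[0,2]$, they satisfy $\abs\zeta\geq1$. The formula
$\log m(\zeta)=\frac12\int_0^M\frac{1+\sigma(y')}{y'-\zeta}\dd y'$ and an integration by parts give
$$
\abs{m(\zeta)}=\Bigl\lvert\frac{M-\zeta}{\zeta}\Bigr\rvert^{1/2}e^{\Re\phi},\qquad
2\phi=-\frac{\Delta(0)}\zeta-\int_0^M\frac{\Delta(y')}{(y'-\zeta)^2}\,\dd y' .
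$$
Here $\abs{\Delta(y')}\leq2K_0\eps$ if $\abs{y'-y}\leq1$, and $\abs{\Delta(y')}\leq K_0$ everywhere. Hence $\abs\phi\leq CK_0$.

The smaller of the numbers $\abs\zeta$, $\abs{M-\zeta}$ is at least $\eps$, and the larger is at least $\max\{1,M/2\}\geq\ell^2/3$. Also, $\abs{M-\zeta}\leq\ell^2$ and $1\leq\abs\zeta\leq1+y$. Consequently, each of the functions
$$
f=m/\ell,\qquad f=\ell\,m/(M-\zeta),\qquad f=-\ell/m
$$
satisfies $\abs{f(\zeta)}\leq Ce^{CK_0}(1+y)\eps^{-1/2}$ at the points \eqref{b7}.

3) By \eqref{b2}, each such $f$ equals a real constant plus $\sum_ir_i/(t_i-\zeta)$, where $t_i\in[0,M]$ and $r_i>0$. The $r_i$ are the entries of $p$, $p'$ and $\wt p$ respectively, except that the second function has one more term, with $t_i=M$ and $r_i=\ell\,m(M)>0$. Taking imaginary parts, we get
$$
\sum_{\abs{t_i-y}\leq\eps}r_i\leq2\eps\abs{f(y+i\eps)}\leq Ce^{CK_0}(1+y)\eps^{1/2}.
$$
We apply this with $y=t_i$, $\eps=\eta(t_i)$, and then with $\eps=1$. For some tame $\Lambda$, the result is
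$$
r_i\leq\Lambda(1+t_i)e^{-t_i/16},\qquad \sum_{\abs{t_i-y}\leq1}r_i\leq\Lambda(1+y).
$$
Since $2\delta<1/16$, summation over unit intervals gives $\sum_ir_i^2e^{2\delta t_i}\leq C\Lambda^2$.
\end{proof}

\begin{lemma}\label{lma.b3}
Let $\delta_n=\delta/(2n+1)$. The sum $\sum_\pi\abs{c_\pi^{(d)}}^2e^{\delta_nY_\pi}$ over paths of order $n$ is tame.
\end{lemma}
\begin{proof}
Put $R_{jk}=V_{jk}^2$ and $\wt R_{jk}=V_{jk}^2\wt s_k^2/s_j^2$. These are the squared entries of two contractions, so all their row and column sums are at most one.

Let $0\leq\theta\leq\delta$, and split each of these matrices into two parts. By the Schur test, the part with $\abs{y_j-\wt y_k}\leq1$ has norm at most $e^\delta$ with respect to $\abs\cdot_\theta$. For the remaining entries, \eqref{b1} and $\wt s_k\leq\ell$ give
$$
R_{jk}\leq p_j\wt p_k,\qquad \wt R_{jk}\leq p_j'\wt p_k ,
$$
so this part has norm at most $(\abs p_\delta+\abs{p'}_\delta)\abs{\wt p}_\delta$. The same holds for the transposed matrices. By Lemma~\ref{lma.b2}, the norms of $\wt R$ and $R^\top$ are thus bounded by a tame $\Lambda$ independent of $\theta$.

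With $E=D(e^{\delta_ny})$ and $\wt E=D(e^{\delta_n\wt y})$, our sum equals $p^\top(E\wt R\wt ER^\top)^nEp'$. Each of the $2n+1$ diagonal factors is an isometry from $\abs\cdot_\theta$ to $\abs\cdot_{\theta-\delta_n}$. Hence the sum is at most $\Lambda^{2n}\abs p_0\abs{p'}_\delta$.
\end{proof}

\subsection{The limit of infinite rank}

\begin{lemma}\label{lma.b4}
Almost surely, for every path the limits $c_\pi=\lim_d c_\pi^{(d)}$ and $\xi_\pi=\lim_d\xi_\pi^{(d)}$ exist, and $c_\pi\neq0$. For almost all gaps, the series over paths of order $n$,
\begin{equation}
X_{n,k}=\sum_\pi\xi_\pi^kc_\pi\Psi_\pi,
\label{b8}
\end{equation}
converge in mean square with respect to the phases. We have $x_n(u_d)\to X_{n,0}$ and $b_n(u_d)\to X_{n,1}$ in probability. For every $n$ there are $p>0$ and $C$ such that
\begin{equation}
(\bbE\abs{X_{n,k}}^p)^{1/p}\leq C^{k+1}k!,\qquad k\geq0.
\label{b9}
\end{equation}
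\end{lemma}
\begin{proof}
1) For fixed $J$ and $x<y_J$,
$$
\log\prod_{i=J}^d\frac{\wt y_i-x}{y_i-x}=\frac12\log\frac{M-x}{y_J-x}+\frac12\int_{y_J}^M\frac{\sigma(y)}{y-x}\,\dd y .
$$
Almost surely $Z_d$ converges and $\alpha_j\to0$, so $\sigma$ has a bounded primitive on $[0,\infty)$. Hence the last integral converges as $d\to\infty$. By \eqref{b1}, $\tau_j^2/\sqrt M$ and $\varkappa_k^2\sqrt M$ have finite positive limits. Also, $s_j/\sqrt M\to1$ and $\wt s_k/\sqrt M\to1$. Thus $V_{jk}$ and $c_\pi^{(d)}$ have finite non-zero limits. Clearly $\xi_\pi^{(d)}$ converges, and $\abs{\xi_\pi^{(d)}}\leq\abs{Z_d}+Y_\pi$.

2) By Lemma~\ref{lma.b3}, \eqref{b6} and Fatou's lemma, the variable $\Lambda=e^{\delta_n\abs Z}\sum_\pi c_\pi^2e^{\delta_nY_\pi}$ has a finite moment of some positive order. Since $\xi^{2k}\leq(2k)!\,\delta_n^{-2k}e^{\delta_n\abs\xi}$, inequality \eqref{b5} shows that \eqref{b8} converges and
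$$
\bbE_\psi\abs{X_{n,k}}^2\leq n!(n+1)!\,(2/\delta_n)^{2k}(k!)^2\Lambda .
$$
For small $p$, Jensen's inequality now gives \eqref{b9}.

3) For $k=0,1$, consider $\sum_\pi\abs{(\xi^{(d)}_\pi)^kc_\pi^{(d)}-\xi_\pi^kc_\pi}^2$. The terms with $Y_\pi\leq r$ are finite in number and tend to zero almost surely. By Lemma~\ref{lma.b3} and step 2, the sum of the other terms tends to zero in probability as $r\to\infty$, uniformly in $d$. So the whole sum tends to zero in probability, and it remains to use \eqref{b4} and \eqref{b5}.
\end{proof}

We define $u_\infty=\sum_nX_{n,0}z^n$.

\section{Identification of the limit}\label{sec.c}

\subsection{Gaussian sums}
Partial fractions give
\begin{equation}
\sum_{k+l=r}\frac1{\omega_k\omega_l}=\frac{2h_{r+1}}{r+2},\qquad
\sum_{k\geq0}\frac1{\omega_k\omega_{k+q}}=\frac{h_q}q\quad(q\geq1).
\label{c1}
\end{equation}
We denote by $Q_N$ the conditional expectation in $L^2(\mu)$ given $x_0,\dots,x_{N-1}$, and set
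$$
\Xi_n=\sum_{k+l=m+n}\frac{\omega_n}{\omega_k\omega_l\omega_m},\qquad
\Gamma_n=\sum_{q=1}^nh_q\Bigl(\frac1q+\frac1{q+1}\Bigr),\qquad c_*=\sum_{j\geq1}\frac1{j^2}.
$$

\begin{lemma}\label{lma.c1}
We have $\Xi_n=2c_*+2\Gamma_n\leq C\log^2(n+2)$. The sequences $b_n^{[N]}$, $\rho_q^{[N]}$ $(q\geq1)$, $\calN_N$, $\calE_N$ converge in $L^2(\mu)$ and almost everywhere. The limits satisfy
\begin{gather}
q\norm{\rho_q}_2^2=h_q,\qquad \omega_n\norm{b_n}_2^2=4\Gamma_n+8\omega_n^{-2},
\label{c2}
\\
Q_Nb_n=b_n^{[N]}\quad(N>n),\qquad \norm{b_n-b_n^{[N]}}_2\leq CN^{-1/3}\quad(N>2n).
\label{c3}
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{c1}, $\Xi_n=2\sum_{j\geq1}h_{j+n}\bigl(\frac1j-\frac1{j+n+1}\bigr)$. Summation by parts gives $\Xi_0=2c_*$, and telescoping gives
$$
\frac{\Xi_n-\Xi_{n-1}}2=\sum_{j\geq1}\frac1{j(j+n)}+\frac{h_n}{n+1}=\frac{h_n}n+\frac{h_n}{n+1}.
$$
Distinct monomials in $b_n$ are orthogonal, and for $N>n$ the operator $Q_N$ annihilates those containing an index $\geq N$. The same is true for $\rho_q$. Removing the terms excluded by the prime, we find
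$$
\omega_n\norm{b_n}_2^2=2(\Xi_n-2c_*+\omega_n^{-2})+6\omega_n^{-2}.
$$
With \eqref{c1}, this gives \eqref{c2}. If $N>2n$, all terms of $b_n-b_n^{[N]}$ have $m\geq N/2$, so its squared norm is $O(N^{-1}\log(N+1))$. Finally, the Wick powers $\calN_N$, $\calE_N$ are martingales with variances at most $c_*$ and $4\sum_n\Xi_n\omega_n^{-2}$. All the convergence statements follow from the martingale convergence theorem.
\end{proof}

\subsection{Integration by parts}
We write $\bbE_dF=\bbE F(u_d)$ and $J=\Tr H_u^2$. By \eqref{a7}, $J(u_d)=\sum_{j\leq d}j(\alpha_j+\beta_j)$. Proposition~\ref{prp.a}(ii) then shows that the law of $u_d$ is proportional to $e^{-J}$ times the symplectic volume of $\calM_d$.

The tangent space to $\calM_d$ at $u=A/B$ is $T_u=\{C/B^2:\deg C<2d\}$. It has complex dimension $2d$, is invariant under $S^*$, and contains $u$, $u^2$ and $(zu)'$. Let $\Pi$ be the orthogonal projection onto $T_u$, and $\Pi^\perp=I-\Pi$.

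Let $\calA$ be the algebra generated by the constants, the functions $x_n$, $\rho_q$, $b_n$ of a smooth symbol $u$, and their conjugates. For $F\in\calA$, put $\nabla F=\sum_k(\ov\partial_kF)z^k$. We say that $F$ has \emph{charge} $\nu$ if the substitution $x_n\mapsto e^{i\omega_nt}x_n$ multiplies $F$ by $e^{i\nu t}$. Thus $x_n$ and $b_n$ have charge $\omega_n$, and $\rho_q$ has charge $q$. For $q\geq1$, differentiation gives
\begin{equation}
\begin{gathered}
\nabla\rho_q=S^{*q}u,\qquad \nabla\ov\rho_q=S^qu,\\
\nabla b_n=S^{*n}(u^2)-2x_nu,\qquad \partial_kb_n=2\rho_{n-k}\mathbf 1_{k\neq n}-2x_n\ov x_k .
\end{gathered}
\label{c4}
\end{equation}
In particular, $\nabla\rho_q$ and $\nabla b_n$ belong to $T_u$.

\begin{lemma}\label{lma.c2}
If $F,G\in\calA$ and $F$ has charge $\nu$, then
\begin{equation}
\nu\,\bbE_d(G\ov F)=\bbE_d\bigl((\Pi\nabla\ov F,\nabla\ov G)-(\Pi\nabla G,\nabla F)\bigr).
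\label{c5}
\end{equation}
\end{lemma}
\begin{proof}
1) Denote the integrand on the right by $\{G,\ov F\}$. Up to a constant factor, it is the Poisson bracket of $G$ and $\ov F$ on $\calM_d$. By \eqref{c4} and the embedding $W^{1/2,2}\subset L^4(\bbT)$, the elements of $\calA$ and their gradients are bounded by powers of $1+J$, up to constants. So both sides of \eqref{c5} are finite.

Since $\nabla J=(zu)'\in T_u$, we have $\{J,\ov F\}=\nu\ov F$. Take a smooth $\varphi:\bbR\to[0,1]$ with $\varphi=0$ on $(-\infty,1]$ and $\varphi=1$ on $[2,\infty)$, and put
$$
\chi=(1-\varphi(\eps J))\prod_{j\leq d}\varphi(\alpha_j/\eps)\varphi(\beta_j/\eps).
$$
This function has compact support in $\calM_d$, so the integral of $\{\chi Ge^{-J},\ov F\}$ against the symplectic volume vanishes. In other words,
$$
\nu\,\bbE_d(\chi G\ov F)=\bbE_d(\chi\{G,\ov F\})+\bbE_d(G\{\chi,\ov F\}).
$$
We must show that the last term tends to zero with $\eps$. Differentiation of the first factor of $\chi$ contributes $O(\eps)$. The factor containing a gap $g$ contributes at most
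\begin{equation}
C\eps^{-1}\bbE_d\bigl(\mathbf 1_{\eps\leq g\leq2\eps}\,\abs G\,\abs{\{g,\ov F\}}\bigr).
\label{c6}
\end{equation}

2) By Lemma~\ref{lma.b1} and \eqref{b4}, the generators of $\calA$ are trigonometric polynomials in the phases, with one term for each path. Their coefficients are polynomially bounded in $J$, because $\abs{V_{jk}}$, $\abs{V_{jk}}\wt s_k/s_j$ and $\tau_j/s_j$ are at most one. Hence $\{g,\ov F\}$, which is a combination of derivatives in the phases, is polynomially bounded too. We claim that it tends to zero as $g\to0$, the other gaps being fixed and positive. By the Leibniz rule, it suffices to consider the generators.

If $g=\beta_d=\wt s_d^2$, the derivative is in $\arg\wt\psi_d$, and $\wt\psi_d$ always comes with the factor $\wt s_d$. Otherwise $g=\abs{s_j^2-\wt s_k^2}$ for two neighbouring singular values, and the derivatives are in $\arg\psi_j$ and $\arg\wt\psi_k$. By \eqref{b1}, the numbers
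$$
\tau_j,\qquad V_{jk'}\quad(k'\neq k),\qquad V_{j'k}\quad(j'\neq j)
$$
tend to zero. Any path visiting $s_j$ or $\wt s_k$ picks up one of these factors at its first such visit. This proves the claim.

Now $g$ has a bounded density and is independent of the other variables. After the substitution $g=\eps g'$, dominated convergence shows that \eqref{c6} tends to zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.inv}(i)}
1) Put $\eps_n(d)=\bbE_d\norm{\Pi^\perp z^n}^2$. Since $T_u$ is invariant under $S^*$, we have $\Pi S=\Pi S\Pi$, so $\eps_n(d)$ is non-decreasing in $n$. Further, $\sum_k(1-\eps_k(d))=\dim T_u=2d$. Taking $F=G=x_k$ in \eqref{c5} gives $\omega_k\bbE_d\abs{x_k}^2=1-\eps_k(d)$. For $n<d$, splitting the sum at $k=n$ and $k=d$, we obtain
$$
h_d=\bbE_d\norm u^2=\sum_k\frac{1-\eps_k(d)}{\omega_k}\leq h_n+(1-\eps_n(d))h_d+2 .
$$
Therefore
\begin{equation}
\eps_n(d)\leq(h_n+2)/h_d\to0,\qquad d\to\infty.
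\label{c7}
\end{equation}

2) Taking $F=G=x_n^k$ in \eqref{c5} gives $\omega_n\bbE_d\abs{x_n}^{2k}\leq k\,\bbE_d\abs{x_n}^{2k-2}$, whence
\begin{equation}
\bbE_d\abs{x_n}^{2k}\leq k!\,\omega_n^{-k}.
\label{c8}
\end{equation}
By Lemma~\ref{lma.b4}, $x_n(u_d)\to x_n(u_\infty)$ in every $L^p(\Omega)$, $p<\infty$. Dominated convergence in $n$ gives $u_d\to u_\infty$ in $L^2(\Omega;W^{-\gamma,2})$.

Now take $F=x_n$ and $G\in\calP$. By \eqref{c7} and \eqref{c8}, the projection in \eqref{c5} can be dropped in the limit, and we get
$$
\omega_n\bbE(\ov x_nG)(u_\infty)=\bbE(\partial_nG)(u_\infty).
$$
This relation and its conjugate determine all moments by induction on the degree, and both hold for $\mu$. Gaussian measures are determined by their moments, so $u_\infty$ has law $\mu$.
\qed

\subsection{The limit of the nonlinearity}
The function $b_n$ depends on infinitely many coordinates, so the next statement does not follow from Theorem~\ref{thm.inv}(i).

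\begin{lemma}\label{lma.c3}
Almost surely, $X_{n,1}=b_n(u_\infty)$.
\end{lemma}
\begin{proof}
1) Call $F\in\calA$ \emph{approximable} if $F^{[N]}$ has a limit in $L^2(\mu)$, also denoted by $F$, and
$$
\lim_{N\to\infty}\limsup_{d\to\infty}\bbE_d\abs{F-F^{[N]}}^2=0 .
$$
These functions form a linear space which contains $\calP$ and is closed under conjugation. If $F$ and $G$ are approximable, then $\bbE_d(F\ov G)\to\int F\ov G\,\dd\mu$. By Lemma~\ref{lma.b4} and Fatou's lemma, it suffices to prove that $b_n$ is approximable.

We use the Hermitian form
$$
[G,F]=\sum_k\bigl(\partial_kG\,\ov{\partial_kF}-\ov\partial_kG\,\ov{\ov\partial_kF}\bigr),
$$
which is the integrand in \eqref{c5} with $\Pi$ omitted. If $F,G\in\calP$ and $F$ has charge $\nu$, Gaussian integration by parts gives
\begin{equation}
\int[G,F]\,\dd\mu=\nu\int G\ov F\,\dd\mu .
\label{c9}
\end{equation}

2) Let $F\in\calA$ have charge $\nu>0$, and let $F^{[N]}$ converge in $L^2(\mu)$. We claim that $F$ is approximable, provided that
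\begin{enumerate}[\rm (a)]
\item $\nabla F\in T_u$ on every $\calM_d$;
\item all $\partial_kF$, $\ov\partial_kF$ are approximable;
\item $\bbE_d[F,F]\to\nu\norm F_2^2$.
\end{enumerate}
Indeed, put $G=F^{[N]}$ and apply \eqref{c5} with both functions equal to $F-G$. By (a),
$$
\nu\,\bbE_d\abs{F-G}^2\leq\bbE_d\bigl([F,F]-2\Re[F,G]+[G,G]\bigr)+\bbE_d\norm{\Pi^\perp\nabla G}^2 .
$$
The last term tends to zero by \eqref{c7} and \eqref{c8}. The sum defining $[F,G]$ is finite, so (b) and \eqref{c9} give
$$
\lim_{d\to\infty}\bbE_d[F,G]=\lim_{K\to\infty}\int[F^{[K]},G]\,\dd\mu=\nu\int F\ov G\,\dd\mu .
$$
Likewise $\bbE_d[G,G]\to\nu\norm G_2^2$. With (c), we obtain $\limsup_d\bbE_d\abs{F-G}^2\leq\norm{F-G}_2^2$, which proves the claim.

3) For $F=\rho_q$, $q\geq1$, conditions (a) and (b) follow from \eqref{c4}. Moreover, $[\rho_q,\rho_q]=\sum_{k<q}\abs{x_k}^2$, whose mean tends to $h_q$. By \eqref{c2}, this is (c). So $\rho_q$ is approximable, and \eqref{c4} now shows that $b_n$ satisfies (a) and (b).

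4) It remains to verify (c) for $b_n$. Write $U=\norm u_{L^4(\bbT)}^4=\sum_{q\in\mathbb Z}\abs{\rho_q}^2$. The $n$-th Fourier coefficient of $\abs u^2u$ is $b_n+2\rho_0x_n$, so \eqref{c4} yields
\begin{align*}
\norm{\nabla\ov b_n}^2&=2(U-\rho_0^2)+4\sum_{q=1}^n\abs{\rho_q}^2-8\Re\ov x_n(b_n+\rho_0x_n)+4\rho_0\abs{x_n}^2,
\\
\norm{\nabla b_n}^2&=U-\sum_{r<n}\abs{\wh{u^2}(r)}^2-4\Re\ov x_n(b_n+2\rho_0x_n)+4\rho_0\abs{x_n}^2 .
\end{align*}
Subtracting, we get
\begin{equation}
[b_n,b_n]=(U-2\rho_0^2)+4\sum_{q=1}^n\abs{\rho_q}^2+\sum_{r<n}\abs{\wh{u^2}(r)}^2-4\Re\ov x_nb_n .
\label{c10}
\end{equation}
The first term is a function of the gaps. Indeed, by \eqref{a4} and \eqref{a7}, for $u=u_d$,
$$
U=2\norm{H_uu}^2-\rho_0^2=\Tr H_u^4-\Tr K_u^4=\sum_{j\leq d}\alpha_j(\alpha_j+2\wt s_j^2)=\rho_0^2+2\sum_{j\leq i\leq d}\alpha_j\beta_i ,
$$
where $\rho_0=\sum_{j\leq d}\alpha_j$. The two terms on the right have the same mean, $h_d^2+\sum_{j\leq d}j^{-2}$. Hence
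$$
\bbE_d(U-2\rho_0^2)=0 .
$$
By step 3 and \eqref{c1}, the means of the two sums in \eqref{c10} tend to $4\sum_{q\leq n}h_q/q$ and $4\sum_{q\leq n}h_q/(q+1)$. Using also \eqref{c5} and (a), we arrive at
\begin{equation}
\omega_n\bbE_d\abs{b_n}^2+\bbE_d\norm{\Pi^\perp\nabla\ov b_n}^2=\bbE_d[b_n,b_n]=4\Gamma_n-4\Re\bbE_d(\ov x_nb_n)+o(1).
\label{c11}
\end{equation}

5) Since $\abs{\bbE_d(\ov x_nb_n)}^2\leq\bbE_d\abs{b_n}^2$, both terms on the left of \eqref{c11} are bounded in $d$. By \eqref{c7}, it follows that $\bbE_d(\Pi^\perp z^n,\Pi^\perp\nabla\ov b_n)\to0$. So \eqref{c5} with $F=x_n$, $G=b_n$ gives
$$
\omega_n\bbE_d(\ov x_nb_n)=\bbE_d(\partial_nb_n)+o(1)=-2\,\bbE_d\abs{x_n}^2+o(1)\to-2/\omega_n .
$$
Thus $\bbE_d[b_n,b_n]\to4\Gamma_n+8\omega_n^{-2}$. By \eqref{c2}, this is exactly (c).
\end{proof}

\section{The Liouville operator and the flow}\label{sec.d}

\subsection{Preliminaries}
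Let $\calK_r$ be the closure in $L^2(\mu)$ of the polynomials of degree at most $r$. By hypercontractivity \cite[Chapter 5]{Janson} and H\"older's inequality, for all $0<p,q<\infty$,
\begin{equation}
\norm F_q\leq C_{p,q}^{\,r}\norm F_p,\qquad F\in\calK_r .
\label{d1}
\end{equation}
We identify $L^2(\mu)$ with a Fock space in which $\calK_r\ominus\calK_{r-1}$ is the $r$-particle subspace. The annihilation operators are $a_n=\omega_n^{-1/2}\partial_n$ and $c_n=\omega_n^{-1/2}\ov\partial_n$, and
\begin{equation}
x_n=\omega_n^{-1/2}(a_n^*+c_n),\qquad \ov x_n=\omega_n^{-1/2}(c_n^*+a_n).
\label{d2}
\end{equation}
We use a standard bound for a sum of normally ordered quartic monomials of one type. On $\calK_r$, its norm is at most $C_r$ times the $\ell^2$ operator norm of the coefficient array, viewed as a matrix from the annihilated indices to the created ones.

\subsection{Powers of the Liouville operator}

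\begin{lemma}\label{lma.d1}
Let $N\geq2$, and let $F\in\calK_r$ depend only on $x_0,\dots,x_{N-1}$. Then for $K\geq2N$,
$$
\norm{\calL F}_2\leq C_r(\log N)\norm F_2,\qquad
\norm{(I-Q_K)\calL F}_2\leq C_rN^{3/2}K^{-1/3}\norm F_2 .
$$
\end{lemma}
\begin{proof}
1) We have $\sum_n(\norm{a_nF}_2^2+\norm{c_nF}_2^2)\leq r\norm F_2^2$. The second bound follows from this, \eqref{c3} and \eqref{d1}, by applying H\"older's inequality to each term. In the same way, the part of $\calL F$ arising from the terms $\abs{x_n}^2x_n$ in \eqref{a2} has norm at most
$$
C_r\sum_n\omega_n^{-1}(\norm{a_nF}_2+\norm{c_nF}_2)\leq C_r\norm F_2 .
$$
This part of $\calL$ generates rotations of the individual coordinates, so it is symmetric. Hence the remaining part $\calL'$ is symmetric as well. By \eqref{d2}, with $\kappa=(\omega_k\omega_l\omega_m\omega_n)^{-1/2}$,
$$
\calL'=\sideset{}{'}\sum_{k+l=m+n}\kappa\,\omega_n\Bigl((a_k^*+c_k)(a_l^*+c_l)(c_m^*+a_m)a_n-(a\leftrightarrow c)\Bigr).
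$$
The restriction on the indices is equivalent to $\{k,l\}\cap\{m,n\}=\varnothing$. In particular, normal ordering produces no commutators. Write $\calL'=\calL_++\calL_0+\calL_-$, according to whether the number of particles is raised, preserved or lowered. We may assume that $F$ is an $r$-particle vector. All annihilated indices are then less than $N$.

2) We have $\calL_+=\sum'\kappa\,\omega_n(a_k^*a_l^*c_m^*a_n-c_k^*c_l^*a_m^*c_n)$. The columns of the coefficient matrix have disjoint supports, and their squared norms are at most $\Xi_n\leq C\log^2N$. This gives the required bound for $\calL_+$.

3) After exchanging $(k,l)$ with $(m,n)$ in one of the mixed terms, we find
$$
\calL_0=\sideset{}{'}\sum\kappa\,\omega_n(a_k^*a_l^*a_ma_n-c_k^*c_l^*c_mc_n)+2\sideset{}{'}\sum\kappa\,(n-l)\,a_k^*c_m^*c_la_n .
$$
The first coefficient matrix splits into blocks with fixed $k+l=m+n=j<2N$. By \eqref{c1} and $\omega_n\leq j+2$, such a block has Hilbert--Schmidt norm at most $2h_{j+1}$. The matrix $\kappa\,(n-l)$ splits into blocks with fixed $k-m=n-l=q$, where $0<\abs q<N$. By \eqref{c1}, such a block has Hilbert--Schmidt norm at most $h_{\abs q}$. This gives the bound for $\calL_0$.

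4) Each term of $\calL_-$ has at least three annihilated indices, so $G=\calL_-F\in\calK_{r-1}$ depends only on $x_0,\dots,x_{2N-1}$. By symmetry and step 2,
$$
\norm G_2^2=\int(\calL'F)\ov G\,\dd\mu=\int F\,\ov{\calL_+G}\,\dd\mu\leq C_r(\log N)\norm F_2\norm G_2 ,
$$
which is the bound for $\calL_-$.
\end{proof}

Let $\calD_r$ be the set of $F\in\calK_r$ such that $\norm{F-Q_NF}_2=O(N^{-\theta})$ for some $\theta>0$. By \eqref{d1}, the union $\calD=\bigcup_r\calD_r$ is an algebra containing $\calP$.

\begin{lemma}\label{lma.d2}
The domain of $\calL$ contains $\calD$. We have $\calL\calD_r\subset\calD_{r+2}$, and $\calL$ satisfies the Leibniz rule on $\calD$. If $v$ is an admissible solution and $F\in\calD$, then for all $t_0,t$, almost surely
\begin{equation}
F(v(t))=F(v(t_0))-i\int_{t_0}^t(\calL F)(v(t'))\,\dd t' .
\label{d3}
\end{equation}
\end{lemma}
\begin{proof}
For $F\in\calD_r$, write $F=\sum_NF_N$ over $N=2,4,8,\dots$, where $F_2=Q_2F$ and $F_N=(Q_N-Q_{N/2})F$ for $N\geq4$. Then $\norm{F_N}_2\leq CN^{-\theta}$. By Lemma~\ref{lma.d1}, the series $\sum_N\calL F_N$ converges in $\calK_{r+2}$, so $F$ is in the domain of $\calL$. For large $K$, splitting this series at $N=K^{1/9}$ gives
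$$
\norm{(I-Q_K)\calL F}_2\leq C\bigl(K^{-1/6}+K^{-\theta/9}\log K\bigr),
$$
and so $\calL F\in\calD_{r+2}$.

By \eqref{d1}, along the dyadic sequence $Q_NF\to F$ and $\calL Q_NF\to\calL F$ in every $L^q(\mu)$, $q<\infty$. The Leibniz rule and \eqref{d3} hold for polynomials. Both pass to the limit; for \eqref{d3} we use H\"older's inequality and the bound on the densities.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.L}}
1) By Lemma~\ref{lma.d2}, $\calL^kx_n$ exists and lies in $\calD_{2k+1}$. Since $\Psi_\pi\circ\Theta_t=e^{-it\xi_\pi}\Psi_\pi$, termwise integration of \eqref{b8} shows that for every $t$, almost surely
\begin{equation}
X_{n,k}\circ\Theta_t=X_{n,k}-i\int_0^tX_{n,k+1}\circ\Theta_{t'}\,\dd t' .
\label{d4}
\end{equation}
Define $v_*(t)$ to be the power series whose coefficients are the right sides of \eqref{d4} with $k=0$. It is a modification of $u_\infty\circ\Theta_t$ with continuous coefficients, and it has law $\mu$ at each time. By Lemma~\ref{lma.c3}, $v_*$ is an admissible solution.

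2) We claim that $X_{n,k}=(\calL^kx_n)(u_\infty)$ almost surely. This holds for $k=0$. If it holds for some $k$, compare \eqref{d4} with \eqref{d3} for $F=\calL^kx_n$ and $v=v_*$. Almost surely, the two integrals agree for all rational $t$, and hence for all $t$. So the integrands agree almost surely for almost every $t'$. Since $\Theta_{t'}$ preserves $\bbP$, the claim follows for $k+1$.

Now \eqref{b9} says that $\norm{\calL^kx_n}_p\leq C^{k+1}k!$, with $p>0$ independent of $k$. Applying \eqref{d1} with $r=2k+1$, we obtain
\begin{equation}
\norm{\calL^kx_n}_q\leq C_{n,q}^{k+1}k!,\qquad q<\infty,
\label{d5}
\end{equation}
which includes \eqref{a8}.

3) Since $\calL\ov F=-\ov{\calL F}$, the same bounds hold for $\ov x_n$. By the Leibniz rule and H\"older's inequality, $\norm{\calL^kF}_2\leq C_F^{k+1}k!$ for every $F\in\calP$. Thus the closed symmetric operator $\calL$ has a dense set of analytic vectors. By Nelson's theorem \cite[Theorem X.39]{RS}, it is self-adjoint.
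\qed

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem~\ref{thm.flow}]
1) By Theorem~\ref{thm.L}, the sets $(\calL\pm i)\calP$ are dense. For $F\in\calP$,
$$
(\calL_N\pm i)^{-1}(\calL\pm i)F-F=(\calL_N\pm i)^{-1}(\calL-\calL_N)F\to0 .
$$
So $\calL_N\to\calL$ in the strong resolvent sense. By Trotter's theorem \cite[Theorem VIII.21]{RS}, $e^{-it\calL_N}\to e^{-it\calL}$ strongly for every $t$. For $N>n$ we have
\begin{equation}
x_n\circ\Phi_N(t)=x_n-i\int_0^te^{-it'\calL_N}b_n^{[N]}\,\dd t' ,
\label{d6}
\end{equation}
and the integrand converges to $e^{-it'\calL}b_n$ in $L^2([-T,T];L^2(\mu))$. Hence each coordinate converges in $L^2(\mu;C([-T,T]))$. Moreover, by \eqref{c2}, for all $N$ and $n$,
$$
\int\sup_{\abs t\leq T}\abs{x_n\circ\Phi_N(t)}^2\,\dd\mu\leq C_T\,\omega_n^{-1}\log^2(n+2).
$$
This is summable against $\omega_n^{-2\gamma}$, which proves the convergence in (i).

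2) The limit $\Phi(t)$ preserves $\mu$, because every $\Phi_N(t)$ does. The identity $e^{-it\calL}F=F\circ\Phi(t)$ holds for bounded continuous functions of finitely many coordinates, and hence on all of $L^2(\mu)$. It gives the group property, and shows that \eqref{d6} becomes \eqref{a3} in the limit. Passing to the limit in $e^{-it\calL_N}\calN_N=\calN_N$ and $e^{-it\calL_N}\calE_N=\calE_N$, we obtain the conservation laws. This proves (i) and (ii).

3) Let $v$ be an admissible solution, and let $q$ be the exponent dual to $p$. Iterating \eqref{d3} and using \eqref{d5}, for $t_0,t\in[-T,T]$ we get
$$
\bbE\Bigl\lvert x_n(v(t))-\sum_{j<k}\frac{(-i(t-t_0))^j}{j!}(\calL^jx_n)(v(t_0))\Bigr\rvert\leq C_TC_{n,q}^{k+1}\abs{t-t_0}^k .
$$
Thus $t\mapsto x_n(v(t))$ is a real analytic function on $\bbR$ with values in $L^1$, and its Taylor coefficients at zero are determined by $v(0)$. The process $\Phi(t)v(0)$ is also an admissible solution, with the same initial value. By analytic continuation, the two agree almost surely at each time. By continuity, almost surely they agree at all times.
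\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.inv}(ii)]
1) Theorem~\ref{thm.flow}(iii) gives $v_*(t)=\Phi(t)u_\infty$, which is the required identity. In particular, on a set of full measure $u_\infty$ determines the trajectory $v_*$. We show that this trajectory determines the gaps and the phases.

2) A non-trivial integer combination of the $\lambda_j$, $\wt\lambda_k$ is a non-trivial linear combination of the independent gaps, so it vanishes with probability zero. Hence for almost all gaps these frequencies are rationally independent, and $\Theta_t$ is ergodic on the torus of phases. Apply Birkhoff's theorem to the squared moduli of the remainders of the series \eqref{b8} with $k=0$. Their time averages tend to zero as more terms are taken. Therefore, almost surely, for all real $\xi$ at once,
\begin{equation}
\lim_{T\to\infty}\frac1T\int_0^Tx_n(v_*(t))e^{it\xi}\,\dd t=\sum_{\pi:\ \xi_\pi=\xi}c_\pi\Psi_\pi .
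\label{d7}
\end{equation}

3) For $n=0$, the right side of \eqref{d7} is non-zero precisely at the points $\lambda_1>\lambda_2>\cdots$, and at $\lambda_j$ it is a positive multiple of $\psi_j$. This determines all $\lambda_j$ and $\psi_j$.

For $n=1$, the paths $(j,k,j')$ and $(j',k,j)$ have the same coefficient $c_\pi$. So the right side is non-zero precisely at the points $\lambda_j+\lambda_{j'}-\wt\lambda_k$. By rational independence, the $\wt\lambda_k$ are exactly those $\xi$ for which both $2\lambda_1-\xi$ and $2\lambda_2-\xi$ are such points. The value at $2\lambda_1-\wt\lambda_k$ is a positive multiple of $\psi_1^2\wt\psi_k$, which determines $\wt\psi_k$. Finally, $\alpha_j=\lambda_j-\wt\lambda_j$ and $\beta_j=\wt\lambda_j-\lambda_{j+1}$.

Thus $u_\infty$ is injective on a Borel set of full measure. By the Lusin--Souslin theorem, its inverse is measurable.
\end{proof}

\end{document}
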